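\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{construction}{Construction}[section]

\newcommand{\GF}{\mathrm{GF}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tp}{\mathsf{T}}

\begin{document}
\title[Superpolynomially many semifield planes]{Superpolynomially many semifield planes\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{51E15, 12K10, 51E23}
\keywords{semifield, projective plane, spread set, polarity}

\begin{abstract}
A semifield plane is a projective plane coordinatized by a finite division algebra that need not be associative.
Kantor and Williams proved that the number of semifield planes of even order $N$ is not bounded by any polynomial in $N$,
and Kantor conjectured that the same is true for odd order.

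We prove the conjecture in every odd characteristic.
For any prime power $q$ and $N = q^{2^k}$, $k \ge 2$, we construct more than $N^{k-6}$ pairwise non-isomorphic
semifield planes of order $N$, all arising from spreads of $\PG(3,\sqrt{N})$.
For even order this improves the exponent of Kantor and Williams asymptotically by a factor of $\log_2 3$.
We also obtain more than $N^{3k/4-6}$ semifield planes of order $N$ that admit a polarity.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:Introduction}
A {\em presemifield} of order $N > 1$ is a map $X \times Y \to Z$, $(x,y) \mapsto x \circ y$, where
$X$, $Y$ and $Z$ are abelian groups of order $N$, which is additive in each variable and satisfies
$x \circ y \neq 0$ whenever $x \neq 0$ and $y \neq 0$.
The three groups are necessarily isomorphic and elementary abelian, so $N$ is a power of a prime, the {\em characteristic}.
If $X = Y = Z$ and the product has an identity element, we have a {\em semifield}.

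A presemifield defines a projective plane of order $N$, called a {\em semifield plane}.
Its points are $(x,z)$, $(y)$ and $(\infty)$, where $x \in X$, $y \in Y$, $z \in Z$, and its lines are
\begin{align*}
[y,c] &= \{(x,\, x \circ y + c): x \in X\} \cup \{(y)\}, && y \in Y,~ c \in Z,\\
[x] &= \{(x,z): z \in Z\} \cup \{(\infty)\}, && x \in X,\\
[\infty] &= \{(y): y \in Y\} \cup \{(\infty)\}.
\end{align*}
We write $f(N)$ for the number of isomorphism classes of semifield planes of order $N$.

Semifields that are not fields go back to Dickson, \cite{Dickson1906}, and their planes were studied by
Albert, \cite{Albert1960}, and Knuth, \cite{Knuth1965}.
Kantor \& Williams, \cite{KantorWilliams2004}, proved that $f(N)$ is not bounded by a polynomial in $N$ as $N$ runs through the powers of 2.
Their presemifields are defined on $\GF(2^m)$, $m$ odd, by
\begin{equation}\label{eqn:KW}
x \circ y = x y^2 + \sum_i \bigl(T_i(\zeta_i x)\, y + \zeta_i\, T_i(xy)\bigr),
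\end{equation}
where the $T_i$ are the trace maps onto a chain of subfields and the $\zeta_i$ are field elements.
Since the chain has at most $\log_3 m$ steps, this family contains at most $N^{\log_3 \log_2 N + O(1)}$ planes of order $N = 2^m$.

The proof that (\ref{eqn:KW}) has no zero divisors depends on the additivity of squaring, and far fewer planes are known when $N$ is odd.
In his survey \cite{Kantor2006}, Kantor conjectured that $f(N)$ is not polynomially bounded for odd $N$ either.
The largest published count for odd order that we know of is due to G\"olo\u{g}lu \& K\"olsch, \cite{GologluKolsch2024},
who showed that the Taniguchi semifields give about $N^{2/3}$ planes for the most favourable $N$.
There are other large or recent families, for instance \cite{Sheekey2020} and \cite{GologluKolsch2026},
but to our knowledge none has been shown to have more than polynomial size.

Our counting depends on two lemmas.
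Presemifields $\circ$ and $\circ'$ are {\em isotopic} if there are additive bijections $A$, $B$ and $C$ such that
$(Ax) \circ' (By) = C(x \circ y)$ for all $x$ and $y$.
Every presemifield is isotopic to a semifield.

\begin{lemma}\label{lem:Albert}
Two presemifields define isomorphic planes if and only if they are isotopic.
\end{lemma}
\begin{proof}
This is Albert's theorem; see \cite{Albert1960} or \cite{Knuth1965}.
\end{proof}

Let $E$ be a finite field and regard the elements of $E^2$ as column vectors.
In this paper a {\em spread set} over $E$ is an additive group $W$ of $2 \times 2$ matrices over $E$
such that $|W| = |E|^2$ and every non-zero member of $W$ is invertible.
For each non-zero $y \in E^2$, the map $w \mapsto wy$ is then a bijection from $W$ to $E^2$.
Thus $(y,w) \mapsto wy$ is a presemifield of order $|E|^2$, and its plane arises from a spread of $\PG(3,|E|)$.

Spread sets $W$ and $W'$ over $E$ are {\em equivalent} if $W' = AWB$ for some additive bijections $A$ and $B$ of $E^2$.
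It is immediate from the definitions that spread sets with isotopic presemifields are equivalent.
The next lemma is the usual argument with the kernel of a translation plane.

\begin{lemma}\label{lem:classes}
A spread set over $E$ is equivalent to fewer than $|E|^8$ spread sets over $E$.
\end{lemma}
\begin{proof}
Write $|E| = Q = p^e$ with $p$ prime.
For a spread set $W$, let $R(W)$ be the ring of additive maps $E^2 \to E^2$ that commute with
$w_1^{-1} w_2$ for all $w_1, w_2 \in W$, $w_1 \neq 0$.
If $y \neq 0$, the vectors $w_1^{-1} w_2 y$ exhaust $E^2$, and so an element of $R(W)$ that annihilates $y$ is zero.
Hence $R(W)$ is a finite division ring and therefore a field.
It contains the scalar maps, which form its only subfield of order $Q$.

Suppose $W' = AWB$ is also a spread set over $E$.
Then $R(W') = B^{-1} R(W) B$, so $B$ normalizes the field of scalar maps.
Thus $B = \varphi B_1$, where $B_1 \in \GL(2,E)$ and $\varphi$ applies an automorphism of $E$ to both coordinates.
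Put $A_1 = A\varphi$, so that
$$W' = A_1 (\varphi^{-1} W \varphi) B_1.$$
The members of $W'$ and of $\varphi^{-1} W \varphi$ are $E$-linear, and hence $A_1 \in \GL(2,E)$.
There are $e$ choices for $\varphi$, and replacing $(A_1, B_1)$ by $(cA_1, c^{-1}B_1)$, $c \in E \setminus \{0\}$, does not change $W'$.
So the number of possibilities for $W'$ is at most $e\,|\GL(2,E)|^2/(Q-1) < eQ^7 < Q^8$.
\end{proof}

In Section~\ref{sec:Filling} we give a recursive construction of spread sets over a tower of quadratic extensions.

In Section~\ref{sec:Planes} we deduce that $f(N) > N^{k-6}$ for $N = q^{2^k}$ and any prime power $q$ (Theorem~\ref{thm:main}).
Kantor's conjecture follows in every odd characteristic (Theorem~\ref{thm:Kantor}).

In Section~\ref{sec:Polarity} we show that the growth remains superpolynomial
if we count only planes that have a polarity (Theorem~\ref{thm:polarity}).

The plan of the construction has an analogue in design theory.
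Forbes, \cite[Theorem 1.1]{Forbes2021}, adapting a method of Wilson, builds pentagonal geometries
by placing small geometries on the groups of a group divisible design.
The design takes care of pairs of points from different groups, and the small geometries take care of the other pairs.
Because the two tasks are independent, one filling can be exchanged for another,
and this is how he controls the number of opposite line pairs.
The work divides in a similar way for the pairs of matrices in a spread set, each of which must have an invertible difference.
The groups are the cosets of a subgroup.
Pairs from different groups are handled by a smaller spread set, and pairs from the same group by a norm form.
The planes are numerous because the groups can be filled in many ways without disturbing the first of these tasks.

Two algebraic ideas are borrowed.
With all its parameters $\zeta_i$ set to zero, our Construction~\ref{con:filling} is the lifting of
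Hiramine, Matsumoto \& Oyama, \cite{HMO1987}, which was studied further in \cite{Kantor2009}.
The terms that involve the $\zeta_i$ are modelled on the pairs of terms in (\ref{eqn:KW}).
What is new is a way of making such terms cancel in the determinant of a lifted spread set,
which works in every characteristic and survives repeated lifting.

\section{Filling the groups}\label{sec:Filling}
Fix a prime power $q$ and a tower of fields $K_0 \subset K_1 \subset K_2 \subset \cdots$ with $|K_j| = q^{2^j}$.
For each $j \ge 1$, choose $\omega_j \in K_j \setminus K_{j-1}$ and define $I_j: K_j \to K_{j-1}$ by
$$I_j(u + v\omega_j) = v, \qquad u, v \in K_{j-1}.$$
This map is $K_{j-1}$-linear and surjective, and its kernel is $K_{j-1}$.
For $0 \le i < j$, let
$$P^j_i = I_{i+1} \circ I_{i+2} \circ \dots \circ I_j : K_j \to K_i,$$
and let $P^j_j$ be the identity map of $K_j$.
We omit the superscript when the domain is clear.
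The following properties are immediate.
\begin{enumerate}
\item[(P1)] $P^j_i$ is $K_i$-linear and surjective.
\item[(P2)] If $i < j$, then $P^j_i$ vanishes on $K_{j-1}$.
\item[(P3)] If $h \le i \le j$, then $P^j_h = P^i_h \circ P^j_i$. In particular, $P^j_i(x) = 0$ implies $P^j_h(x) = 0$.
\end{enumerate}

Let $j \ge 1$ and let $x$ be a non-zero element of $K_j$.
The {\em level} of $x$ in $K_j$, denoted by $\lambda_j(x)$, is the largest $i < j$ for which $P^j_i(x) = 0$,
or $0$ if there is no such $i$.
By (P3),
\begin{equation}\label{eqn:level}
\textrm{if } \lambda_j(x) > 0, \textrm{ then } P^j_i(x) = 0 \textrm{ for all } i \le \lambda_j(x).
\end{equation}
We say that an additive map $\theta: K_j \to K_j$ is {\em good} if
\begin{equation}\label{eqn:good}
P^j_{\lambda_j(x)}\bigl(x\,\theta(x)\bigr) \neq 0 \quad \textrm{for all non-zero } x \in K_j.
\end{equation}
The lifting of \cite{HMO1987} needs only the weaker condition $x\,\theta(x) \notin K_{j-1}$.
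It is the stronger condition (\ref{eqn:good}) that lets us vary the filling of the groups.

\begin{construction}\label{con:filling}
{\rm
Let $j \ge 1$, let $\theta$ be a good map on $K_j$, and let $\zeta = (\zeta_0, \zeta_1, \dots, \zeta_{j-1})$
be any sequence of $j$ elements of $K_j$.
Write $\bar{u}$ for the conjugate of $u \in K_j$ over $K_{j-1}$.
For $u, v \in K_j$, put
$$\Lambda(u) = \sum_{i=0}^{j-1} P_i(\zeta_i u), \qquad \Gamma(v) = \sum_{i=0}^{j-1} \zeta_i\, P_i(v)$$
and
\begin{equation}\label{eqn:M}
M(u,v) = \begin{pmatrix} \theta(v) + \Lambda(u) & u \\ \bar{u} + \Gamma(v) & v \end{pmatrix}.
\end{equation}
Define $W(\theta,\zeta) = \{M(u,v): u, v \in K_j\}$.
}
\end{construction}

The groups mentioned in the Introduction are the sets of matrices with a given value of $v$.
Part (i) of the next lemma deals with differences inside a group and part (ii) with differences between groups.

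\begin{lemma}\label{lem:det}
In Construction~$\ref{con:filling}$, let $u, v \in K_j$.

$\mathrm{(i)}$ We have $\det M(u,0) = -u\bar{u}$.

$\mathrm{(ii)}$ If $v \neq 0$ and $h = \lambda_j(v)$, then $P_h(\det M(u,v)) = P_h(v\,\theta(v)) \neq 0$.

\noindent Consequently $W(\theta,\zeta)$ is a spread set over $K_j$.
\end{lemma}
\begin{proof}
Expanding the determinant gives
$$\det M(u,v) = v\,\theta(v) - u\bar{u} + \sum_{i=0}^{j-1} c_i, \qquad c_i = P_i(\zeta_i u)\, v - \zeta_i u\, P_i(v).$$
Putting $v = 0$ proves (i).

For (ii), note that $u\bar{u} \in K_{j-1}$ and $h < j$, so $P_h(u\bar{u}) = 0$ by (P2).
We show that $P_h(c_i) = 0$ for each $i$.

Suppose $i \ge h$.
Since $P_i(\zeta_i u)$ and $P_i(v)$ lie in $K_i$, (P1) gives
$$P_i(c_i) = P_i(\zeta_i u)\, P_i(v) - P_i(\zeta_i u)\, P_i(v) = 0,$$
and then $P_h(c_i) = 0$ by (P3).

Suppose $i < h$.
Then $h > 0$, and $P_i(v) = P_h(v) = 0$ by (\ref{eqn:level}).
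Thus $c_i = P_i(\zeta_i u)\, v$ with $P_i(\zeta_i u) \in K_i \subset K_h$, and (P1) gives
$$P_h(c_i) = P_i(\zeta_i u)\, P_h(v) = 0.$$

Therefore $P_h(\det M(u,v)) = P_h(v\,\theta(v))$, which is not zero because $\theta$ is good.

Finally, the map $(u,v) \mapsto M(u,v)$ is additive, and it is injective since $u$ and $v$ form the second column.
So $W(\theta,\zeta)$ is an additive group of order $|K_j|^2$, and by (i) and (ii) its non-zero members are invertible.
\end{proof}

\begin{lemma}\label{lem:distinct}
Distinct pairs $(\theta,\zeta)$ in Construction~$\ref{con:filling}$ give distinct spread sets.
\end{lemma}
\begin{proof}
The only member of $W(\theta,\zeta)$ whose second column has entries $0$ and $v$ is $M(0,v)$,
and its first column has entries $\theta(v)$ and $\Gamma(v)$.
Hence the spread set determines the maps $\theta$ and $\Gamma$.

Suppose sequences $\zeta \neq \zeta'$ give the maps $\Gamma$ and $\Gamma'$, and let $i$ be the largest index with $\zeta_i \neq \zeta'_i$.
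By (P1) there is a $v \in K_j$ with $P_i(v) = 1$.
For $h < i$ we have $P^j_h(v) = P^i_h(1) = 0$ by (P3) and (P2).
Therefore $\Gamma(v) - \Gamma'(v) = \zeta_i - \zeta'_i \neq 0$.
\end{proof}

Next we show that each of these spread sets can serve as the input to the following step.

\begin{lemma}\label{lem:recursion}
Let $\theta$, $\zeta$, $\Lambda$ and $\Gamma$ be as in Construction~$\ref{con:filling}$.
Let $\omega = \omega_{j+1}$ and let $\omega^*$ be its conjugate over $K_j$.
Then the map $\Theta: K_{j+1} \to K_{j+1}$ defined by
$$\Theta(u + v\omega) = \bigl(\theta(v) + \Lambda(u)\bigr) + \bigl(\bar{u} + \Gamma(v)\bigr)\,\omega^*, \qquad u, v \in K_j,$$
is good.
Distinct pairs $(\theta,\zeta)$ give distinct maps $\Theta$.
\end{lemma}
\begin{proof}
Clearly $\Theta$ is additive.
Let $x = u + v\omega$ be non-zero, and write $a = \theta(v) + \Lambda(u)$, $b = \bar{u} + \Gamma(v)$.
Then
$$x\,\Theta(x) = ua + vb\,\omega\omega^* + va\,\omega + ub\,\omega^*.$$
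Both $\omega\omega^*$ and $\omega + \omega^*$ lie in $K_j$.
So $I_{j+1}(\omega\omega^*) = 0$, $I_{j+1}(\omega^*) = -1$ and
\begin{equation}\label{eqn:Theta}
I_{j+1}\bigl(x\,\Theta(x)\bigr) = va - ub = \det M(u,v).
\end{equation}

Suppose $v = 0$.
Then $P^{j+1}_j(x) = 0$ and hence $\lambda_{j+1}(x) = j$.
By (\ref{eqn:Theta}) and Lemma~\ref{lem:det}(i), $P^{j+1}_j(x\,\Theta(x)) = -u\bar{u} \neq 0$.

Suppose $v \neq 0$.
Then $P^{j+1}_j(x) = v \neq 0$ and $P^{j+1}_i(x) = P^j_i(v)$ for $i < j$.
Hence $\lambda_{j+1}(x) = \lambda_j(v) = h$, say.
By (P3), (\ref{eqn:Theta}) and Lemma~\ref{lem:det}(ii),
$$P^{j+1}_h\bigl(x\,\Theta(x)\bigr) = P^j_h\bigl(\det M(u,v)\bigr) \neq 0.$$

Thus $\Theta$ is good.
Since $\{1, \omega^*\}$ is a basis of $K_{j+1}$ over $K_j$, the map $\Theta$ determines $a$ and $b$ as functions of $u$ and $v$.
It therefore determines $W(\theta,\zeta)$, and the last assertion follows from Lemma~\ref{lem:distinct}.
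\end{proof}

\begin{lemma}\label{lem:count}
For $j \ge 1$, there are more than $|K_j|^{j-2}$ good maps on $K_j$.
\end{lemma}
\begin{proof}
For $j = 1$ we need just one good map.
Every non-zero $x \in K_1$ has level $0$, and $\theta(x) = \omega_1 x^q$ is good because $I_1(\omega_1 x^{q+1}) = x^{q+1} \neq 0$.

Assume the result for $j$.
There are $|K_j|^j$ sequences $\zeta$.
So, by Lemma~\ref{lem:recursion}, the number of good maps on $K_{j+1}$ exceeds
$|K_j|^{j-2}\, |K_j|^{j} = |K_{j+1}|^{j-1}$.
\end{proof}

For illustration we write out the first two steps.
Starting from $\theta(x) = \omega_1 x^q$, we obtain for each $\eta \in \GF(q^2)$ the spread set
$$\left\{ \begin{pmatrix} \omega_1 v^q + I_1(\eta u) & u \\ u^q + \eta\, I_1(v) & v \end{pmatrix} : u, v \in \GF(q^2) \right\}.$$
Lemma~\ref{lem:recursion} converts it into a good map $\Theta$ on $\GF(q^4)$.
Then for any $\zeta_0, \zeta_1 \in \GF(q^4)$, the matrices
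$$\begin{pmatrix} \Theta(v) + I_2(\zeta_1 u) + I_1(I_2(\zeta_0 u)) & u \\
u^{q^2} + \zeta_1\, I_2(v) + \zeta_0\, I_1(I_2(v)) & v \end{pmatrix}, \qquad u, v \in \GF(q^4),$$
form a spread set whose plane has order $q^8$.

\section{Planes of order $q^{2^k}$}\label{sec:Planes}
We now combine the construction with the two lemmas of Section~\ref{sec:Introduction}.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power, let $k \ge 2$ and let $N = q^{2^k}$.
Then there exist more than $N^{k-6}$ pairwise non-isomorphic semifield planes of order $N$,
each arising from a spread of $\PG(3,\sqrt{N})$.
\end{theorem}
\begin{proof}
Apply Construction~\ref{con:filling} with $j = k-1$, so that $|K_j| = N^{1/2}$.
By Lemma~\ref{lem:count}, there are more than $N^{(k-3)/2}$ choices for $\theta$, and there are $N^{(k-1)/2}$ choices for $\zeta$.
By Lemmas~\ref{lem:det} and \ref{lem:distinct}, we obtain more than $N^{k-2}$ distinct spread sets over $K_j$.

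By Lemma~\ref{lem:classes}, an equivalence class contains fewer than $|K_j|^8 = N^4$ of them.
Hence they represent more than $N^{k-6}$ classes.
Inequivalent spread sets have non-isotopic presemifields, and by Lemma~\ref{lem:Albert} their planes are not isomorphic.
\end{proof}

\begin{theorem}\label{thm:Kantor}
Let $p$ be a prime and let $c$ be a positive integer.
Then $f(N) > N^c$ whenever $N = p^m$ and $m$ is a positive multiple of $2^{c+6}$.
In particular, for each odd prime $p$, the number of semifield planes of order $N = p^m$ is not bounded by any polynomial in $N$.
\end{theorem}
\begin{proof}
Use Theorem~\ref{thm:main} with $k = c + 6$ and $q = p^{m/2^k}$.
\end{proof}

When $q = p$ is prime, Theorem~\ref{thm:main} reads
$$f(N) > N^{\log_2 \log_p N - 6}, \qquad N = p^{2^k}.$$
For $p = 2$ this exceeds the bound $N^{\log_3 \log_2 N + O(1)}$ on the size of the family (\ref{eqn:KW}), once $k$ is large.
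The reason is that our tower has steps of degree 2, whereas the steps in \cite{KantorWilliams2004} must have odd degree.

One can also see why lifting alone is not enough.
A change of coordinates before lifting to $K_j$ offers only $|K_j|^{O(1)}$ choices,
and the product of these numbers along the tower is $N^{O(1)}$.
In Construction~\ref{con:filling} every smaller field of the tower contributes a further element of $K_j$, giving $|K_j|^j$ choices.

\section{Planes with a polarity}\label{sec:Polarity}
A {\em polarity} of a projective plane is a map of order 2 that interchanges points with lines and preserves incidence.
The plane of a commutative semifield always has one.
For even order, Kantor, \cite{Kantor2003}, derived from (\ref{eqn:KW}) a superpolynomial number of commutative semifields,
again at most $N^{\log_3 \log_2 N + O(1)}$.
For odd order, G\"olo\u{g}lu \& K\"olsch, \cite{GologluKolsch2023}, found roughly $N^{1/4}$ commutative semifields for suitable $N$.
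We obtain more planes with a polarity in both cases, although our products are not commutative.

The first step is to permute the roles of the three groups in a presemifield, as in \cite{Knuth1965}.
Let $W$ be a spread set over a field $E$ of characteristic $p$, let $\Tr$ be the trace from $E$ to $\GF(p)$,
and let $W^*$ be the group of additive maps from $W$ to $\GF(p)$.
For $x, y \in E^2$, define $x \circ_W y \in W^*$ by
$$(x \circ_W y)(w) = \Tr(x^\tp w y), \qquad w \in W.$$
Part (iii) of the next lemma is the familiar way of obtaining a polarity from an anti-automorphism of order 2; compare \cite{Ganley1972}.

\begin{lemma}\label{lem:derived}
Let $W$ and $W'$ be spread sets over $E$.

$\mathrm{(i)}$ The product $\circ_W$ is a presemifield of order $|E|^2$.

$\mathrm{(ii)}$ If $\circ_W$ and $\circ_{W'}$ are isotopic, then $W$ and $W'$ are equivalent.

$\mathrm{(iii)}$ If $W$ is closed under transposition, then the plane of $\circ_W$ has a polarity.
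\end{lemma}
\begin{proof}
(i) The product is additive in each variable, and $|W^*| = |W| = |E|^2$.
If $x$ and $y$ are non-zero, then $wy$ runs through $E^2$ as $w$ runs through $W$.
So $x^\tp w y$ takes every value in $E$, and $x \circ_W y \neq 0$.

(ii) Suppose $(Ax) \circ_{W'} (By) = C(x \circ_W y)$ for all $x$ and $y$.
Let $C^*: W' \to W$ be the bijection dual to $C$, and let $A^\dagger$ be the adjoint of $A$
with respect to the non-degenerate form $\Tr(x^\tp z)$ on $E^2$.
Evaluating both sides at $w' \in W'$ gives
$$\Tr\bigl(x^\tp A^\dagger(w' By)\bigr) = \Tr\bigl(x^\tp (C^* w')\, y\bigr) \quad \textrm{for all } x, y \in E^2.$$
Hence $A^\dagger w' B = C^* w'$ for all $w' \in W'$, and so $W = A^\dagger W' B$.

(iii) Define $\sigma: W^* \to W^*$ by $(\sigma z)(w) = z(w^\tp)$.
Then $\sigma$ is additive, $\sigma^2$ is the identity, and $\sigma(x \circ_W y) = y \circ_W x$.
Interchange points and lines by
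$$(x,z) \leftrightarrow [x, -\sigma z], \qquad (x) \leftrightarrow [x], \qquad (\infty) \leftrightarrow [\infty].$$
The point $(x,z)$ is on the line $[y, -\sigma z']$ if and only if $z + \sigma z' = x \circ_W y$.
On applying $\sigma$ this becomes $z' + \sigma z = y \circ_W x$, which says that $(y,z')$ is on $[x, -\sigma z]$.
As for the other incidences, $(x) \in [x, -\sigma z]$ corresponds to $(x,z) \in [x]$,
while $(x) \in [\infty]$ corresponds to $(\infty) \in [x]$, and $(\infty) \in [\infty]$ corresponds to itself.
\end{proof}

\begin{lemma}\label{lem:transpose}
In Construction~$\ref{con:filling}$, suppose $\bar{\zeta}_i = -\zeta_i$ for $i = 0, 1, \dots, j-1$.
Then $W(\theta,\zeta)$ is closed under transposition.
\end{lemma}
\begin{proof}
Let $S = \{s \in K_j: \bar{s} = -s\}$.
This set is closed under addition and under multiplication by $K_{j-1}$,
and the product of any two of its elements lies in $K_{j-1}$.
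It follows that $\Gamma(v) \in S$ for all $v \in K_j$.
It also follows, by (P2), that $\Lambda$ vanishes on $S$.

Given $u, v \in K_j$, put $u' = \bar{u} + \Gamma(v)$.
Then $\overline{u'} + \Gamma(v) = u$.
Moreover, $u' - u = (\bar{u} - u) + \Gamma(v) \in S$, and so $\Lambda(u') = \Lambda(u)$.
From (\ref{eqn:M}) we conclude that $M(u,v)^\tp = M(u',v)$.
\end{proof}

\begin{theorem}\label{thm:polarity}
Let $q$ be a prime power, let $k \ge 2$ and let $N = q^{2^k}$.
Then there exist more than $N^{3k/4-6}$ pairwise non-isomorphic semifield planes of order $N$ that have a polarity.
\end{theorem}
\begin{proof}
Let $j = k - 1$.
The solutions of $\bar{s} = -s$ in $K_j$ form the kernel of the trace map onto $K_{j-1}$, so there are $|K_{j-1}| = N^{1/4}$ of them.
By Lemmas~\ref{lem:det}, \ref{lem:distinct}, \ref{lem:count} and \ref{lem:transpose},
the number of spread sets over $K_j$ that are closed under transposition exceeds
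$$N^{(k-3)/2}\, N^{(k-1)/4} = N^{(3k-7)/4}.$$
By Lemma~\ref{lem:classes}, they represent more than $N^{(3k-23)/4} > N^{3k/4-6}$ equivalence classes.
Choose one such spread set $W$ from each class.
By Lemmas~\ref{lem:derived} and \ref{lem:Albert}, the planes of the presemifields $\circ_W$ have polarities and are pairwise non-isomorphic.
\end{proof}

Our method has two limitations.
It gives a large exponent for $f(p^m)$ only when $m$ is divisible by a high power of 2,
so it says nothing about odd $p$ and odd $m$.
Nor does it provide new commutative semifields, and we do not know whether their number is polynomially bounded for odd order.
There also remains a wide gap between Theorem~\ref{thm:main} and the upper bound $f(p^m) \le p^{m^3}$
obtained by counting structure constants.
It would be interesting to know whether $f(p^m)$ can be as large as $p^{m^{1+\varepsilon}}$ for some fixed $\varepsilon > 0$ and infinitely many $m$.

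\end{document}
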